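# Simultaneous global exact controllability of Schrödinger equations by a localized real potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real potential preserves the scalar products between solutions of the Schrödinger equation. We prove that, on a closed Riemannian manifold of dimension $d\ge2$, this is the only obstruction to steering finitely many smooth states *exactly* to finitely many others by one smooth potential $V(t,x)$. The potential can be supported in any connected open set $\omega$ from which the free equation is observable in every positive time, for instance any ball in a torus or in a negatively curved surface. The control time depends neither on the states nor on their number. It can be taken arbitrarily small if and only if no nonzero $H^2$ function vanishes on $\omega$. These facts follow from a convex criterion for reachability. The proof combines an open mapping result for high frequencies, an approximation of finite-rank Hamiltonians by continuous families of potentials, and a fixed point argument for low frequencies.

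## 1 Introduction

A quantum particle is controlled by changing the potential it feels, so the control multiplies the state. For exact controllability this is a serious restriction. The control is real, the $L^2$ norm is conserved, and a potential has no direct effect where the state vanishes. If several states must be steered by the same potential, the linearized problem is moreover underactuated. One is led to the following question.

**Q.** *In dimension $d\ge2$, can every orthonormal family of smooth states be steered exactly to every other one, in finite time, by a real potential? Can the potential be localized, and how much time is needed?*

To be precise, let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$. Let $A=-\Delta+V_0$, with $V_0$ smooth and real, and let $\omega\subset M$ be nonempty, open and connected. We consider

$$
i\partial_t\psi_j=(A+V(t,x))\psi_j,\qquad j=1,\dots,N,\tag{E}
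$$

with controls $V$ in $\mathcal V_T:=C_c^\infty((0,T)\times\omega;\mathbb R)$. Except in the Appendix, we assume:

**Hypothesis (O).** *For every $T>0$ there are a compact set $\kappa\subset\omega$ and a constant $C$ such that*
$$
\|f\|_{L^2(M)}^2\le C\int_0^T\|e^{-itA}f\|^2_{L^2(\kappa)}\,dt\qquad\forall f\in L^2(M).
$$

This is trivial for $\omega=M$. It holds for every $\omega$ on $\mathbb R^d/\mathbb Z^d$ [2]. For constant $V_0$, it holds if every geodesic meets $\omega$ [17], and for every $\omega$ on a negatively curved surface [11, 13].

In dimension one, much is known even for finitely many scalar controls. Despite the obstruction of Ball, Marsden and Slemrod [3], local exact controllability holds in suitable spaces [4, 5]. Global results in large time are due to Nersesyan [21] and, for $N$ equations, to Morancey and Nersesyan [19]. Global exact controllability of one equation on the circle, in any time, was recently proved in [23].

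In higher dimension, the exact results we know of are local or require infinite time. Puel [26] uses real space-time potentials near an eigenfunction, on bounded domains with $d\le3$. Beauchard and Laurent [6] prove local results for the planar Schrödinger–Poisson system. Infinite time is treated in [24]. The global results in finite time are approximate. Building on [10], Beauchard and Pozzoli [7] obtain small-time controllability in $L^2$, and Nersesyan [22] obtains it in $H^s$ between nonvanishing states. To our knowledge, **Q** was open even for $N=1$ and $\omega=M$.

We prove the following (Corollary 5.2 and Theorem 7.1).

**(A)** *There is $T_*=T_*(A,\omega)<\infty$ such that, for every $T>T_*$ and every $N$, any two smooth orthonormal $N$-tuples are joined exactly by a solution of (E) with $V\in\mathcal V_T$. One can take $T_*=0$ if and only if no nonzero $H^2$ function vanishes on $\omega$.*

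Our controls are functions of both $t$ and $x$, as in [26]. We claim nothing about finitely many scalar controls, nonsmooth states, or manifolds with boundary.

The proof enlarges the family of potentials to the finite-rank Hamiltonians supported in $\omega$, for which the problem reduces to linear control theory (Section 3). We then show that the enlargement creates no new reachable states, under a strict inequality. Potentials approximate the extended controls in $C^\infty$, *continuously with respect to parameters* (Section 4). The remaining error is removed by an open mapping result at high frequencies (Section 2) and by Brouwer's theorem at low frequencies (Sections 5 and 6). Section 7 treats small times. The Appendix shows that some observability is necessary.

Several ideas are borrowed. The passage from continuous approximating families to exact attainment, through a fixed point theorem, is the method of *abundant* control families of Warga [27], Kaskosz [14], and Palladino and Rampazzo [25]. Enlarging the controls by limits and Lie brackets is the saturation method of [1, 7, 10]; brackets of rank-one Hamiltonians are used in [18]. Linear control by real functions is a key step in [6, 26]. The combination of approximate control, local exact control and time reversal follows [19, 21], and that of damping and null control follows [8].

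### 1.1 Basic notions and notation

#### 1.1.1 Spaces and propagators

Adding a constant to $V_0$ only changes a phase, so we assume $V_0\ge1$. We set
$$
\Lambda=A^{1/2},\qquad \|f\|_k=\|\Lambda^kf\|_{L^2},\qquad P=i\partial_t-A .
$$
For a function of $(t,x)$, the norm $\|\cdot\|_k$ includes the supremum over $t$. For $V\in\mathcal V_T$, we write $U_V$ for the propagator of (E) from $0$ to $T$.

Controls can be concatenated. The *time reversal* $\psi\mapsto\overline{\psi(T-\cdot)}$ maps solutions for $V$ to solutions for $V(T-\cdot)$.

#### 1.1.2 Frames

A *frame* is an $N$-tuple $\Psi=(\psi_1,\dots,\psi_N)$ of functions on $M$, smooth unless otherwise stated. We also regard it as an operator $\mathbb C^N\to L^2$, with norm $\|\Psi\|_{\rm op}$. Thus $\Psi$ is orthonormal when $\Psi^*\Psi=I$, and $hf^*$ denotes the operator $u\mapsto\langle u,f\rangle h$. For injective $X$ we put $\operatorname{pol}X=X(X^*X)^{-1/2}$.

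We write $\Psi\sim\Psi'$ if the two frames coincide outside a compact subset of $\omega$. A frame is *independent on $\omega$* if the functions $\psi_j|_\omega$ are linearly independent. For an orthonormal frame, this is equivalent to

$$
\|(1-\chi)\Psi\|_{\rm op}<1\quad\text{for some }\chi\in C_c^\infty(\omega;[0,1]).\tag{1.1}
$$

#### 1.1.3 Regular operators

Consider a bounded real-linear operator $B$ between finite products of the spaces $L^2$ and $C([0,T];L^2)$. We call it *regular* if, for every integer $k\ge1$, it preserves $H^k$ regularity and $\|[\Lambda^k,B]f\|_0\le C_k\|f\|_{k-1}$. In that case

$$
\|Bf\|_k\le\|B\|\,\|f\|_k+C_k\|f\|_{k-1},\tag{1.2}
$$

and the first constant does not depend on $k$.

Multiplication by smooth functions, complex conjugation, $e^{-itA}$, spectral projections and integration in time are regular. So are sums and compositions of regular operators.

If a regular $B$ is invertible on $(L^2)^N$, then $B^{-1}$ is regular. Indeed, $\Lambda^kB\Lambda^{-k}-B$ is compact, so $B$ is injective and Fredholm of index zero on $(H^k)^N$. It is therefore invertible there, and $[\Lambda^k,B^{-1}]=-B^{-1}[\Lambda^k,B]B^{-1}$.

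## 2 Observability and open mappings

### 2.1 Two consequences of observability

The first lemma is classical; see [9, 12] for the regularity statement.

**Lemma 2.1.** *For every $T>0$ there is a complex-linear regular operator $W_T:L^2\to C([0,T];L^2)$ with the following property. For smooth $f$, the function $w=W_Tf$ is smooth, satisfies $w(0)=f$, and vanishes near $t=T$. Moreover $Pw$ is supported in a fixed compact subset of $(0,T)\times\omega$.*

*Proof.* By (O), for a suitable real $\chi\in C_c^\infty((0,T)\times\omega)$, the regular operator $\Gamma=\int_0^Te^{itA}\chi^2e^{-itA}dt$ is coercive. Solve $Pw=-i\chi^2e^{-itA}\Gamma^{-1}f$ with $w(0)=f$. Duhamel's formula gives $w(T)=0$. ∎

**Lemma 2.2.** *If $\Psi$ is orthonormal, then $\Psi(t)=e^{-itA}\Psi$ is independent on $\omega$ for a dense set of times.*

*Proof.* Otherwise the smooth matrix $\Psi(t)^*1_\omega\Psi(t)$ is singular, and of constant rank, on some interval. Let $c(t)$ be a smooth section of its kernel. Then $\Psi(t)c(t)=0$ on $\omega$, and applying $P$ gives $\Psi(t)\dot c(t)=0$ on $\omega$. The kernel bundle is thus invariant under differentiation, hence constant. So a nonzero free solution vanishes on $\omega$ during a time interval, contrary to (O). ∎

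### 2.2 Nondegenerate frames

For a unit vector $\xi$, let $x_\xi(\sigma)$ be the geodesic with initial velocity $\xi$.

**Definition 2.3.** A frame $Z$ is *nondegenerate* if, for every unit $\xi$, the vectors $(Z\circ x_\xi)^{(l)}(0)$, $0\le l\le d+N$, span $\mathbb C^N$.

**Lemma 2.4.** *Nondegenerate frames are open and dense, for the $C^\infty$ topology, among orthonormal frames.*

*Proof.* Openness follows from the compactness of the unit tangent bundle $SM$. For density, fix $\Psi$. Choose a finite-dimensional space $\mathcal F$ of frames whose $(d+N)$-jets fill the jet space at every point. The map
$$
\mathcal F\times SM\times S^{2N-1}\to\mathbb C^{d+N+1},\qquad (F,\xi,v)\mapsto\Big(\big(((\Psi+F)v)\circ x_\xi\big)^{(l)}(0)\Big)_l
$$
is a submersion. Its zero set has dimension $\dim\mathcal F-4$, so it projects to a null subset of $\mathcal F$. Hence $\Psi+F$ is nondegenerate for some arbitrarily small $F$, and so is $\operatorname{pol}(\Psi+F)$. ∎

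Fix a nondegenerate orthonormal frame $Z_0$. Take $\tau>0$ so small that $Z(t)=e^{-itA}Z_0$ is nondegenerate on $[0,\tau]$. By (O), there is a real $\chi_1\in C_c^\infty((0,\tau)\times\omega)$ such that $\iint|\chi_1e^{-itA}f|^2\ge c\|f\|_0^2$ with $c>0$. Let $\chi\in C_c^\infty((0,\tau)\times\omega)$ be real and equal to $1$ on $\operatorname{supp}\chi_1$.

For $\Phi\in(L^2)^N$, put $u=e^{-itA}\Phi$ and $Z\cdot\bar u=\sum_j z_j\bar u_j$. Define the regular operators

$$
\mathcal B\Phi=\chi^2\operatorname{Im}(Z\cdot\bar u),\qquad
\mathcal G\Phi=-i\int_0^\tau e^{itA}\big((\mathcal B\Phi)Z\big)\,dt .
$$

If $\Phi$ is smooth, then $\mathcal B\Phi\in\mathcal V_\tau$.

**Proposition 2.5.** *There are $c,C>0$ such that*
$$
\operatorname{Re}\langle\mathcal G\Phi,\Phi\rangle\ge c\|\Phi\|_0^2-C\|\Phi\|_0\|\Phi\|_{-1}.
$$

*Proof.* We may assume that $\Phi$ is smooth. We have

$$
\operatorname{Re}\langle\mathcal G\Phi,\Phi\rangle=\iint\chi^2\big(\operatorname{Im}Z\cdot\bar u\big)^2
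=\frac12\iint\chi^2|Z\cdot\bar u|^2-\frac12\operatorname{Re}\iint\chi^2(\bar Z\cdot u)^2 .\tag{2.1}
$$

The last integral is a sum of terms $\iint m\,u_ju_l$, with $m$ smooth and compactly supported in time. Put $v=A^{-1}u_j$, so that $i\partial_tv=u_j$. Integrating by parts in $t$ and then in $x$ gives
$$
2\iint m\,u_ju_l=-\iint\big(i(\partial_tm)v+[A,m]v\big)u_l .
$$
This is $O(\|\Phi\|_{-1}\|\Phi\|_0)$, because $[A,m]$ has order one.

The first integral on the right of (2.1) equals $\int\langle\mathsf mu,u\rangle dt$, where $\mathsf m_{jl}=\chi^2z_j\bar z_l$. We average along geodesics, as in [8, 17]. On $SM\simeq S^*M$ define
$$
\tilde{\mathsf m}(t,\xi)=\int_0^1\mathsf m(t,x_\xi(\sigma))\,d\sigma,\qquad
\mathsf n(t,\xi)=\int_0^1(1-\sigma)\,\mathsf m(t,x_\xi(\sigma))\,d\sigma .
$$
The derivative of $\mathsf n$ along the geodesic flow is $\tilde{\mathsf m}-\mathsf m$.

Let $\mathsf N(t)$ be a matrix pseudodifferential operator of order $-1$ with principal symbol $\mathsf n/(2|\xi|)$, smooth and compactly supported in $t$. Integrating $\frac d{dt}\langle\mathsf Nu,u\rangle$ gives
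$$
\int\langle\mathsf mu,u\rangle\,dt=\int\big\langle(\mathsf m+i[A,\mathsf N]+\partial_t\mathsf N)u,u\big\rangle\,dt .
$$
The operator on the right has order zero and principal symbol $\tilde{\mathsf m}$.

By nondegeneracy, no nontrivial combination of the $z_j(t,\cdot)$ vanishes on a geodesic segment. So $\tilde{\mathsf m}$ is positive definite over $\operatorname{supp}\chi_1$. By compactness, $\tilde{\mathsf m}\ge c_1\chi_1^2I$ everywhere, for some $c_1>0$.

The sharp Gårding inequality for systems [16] states that an operator of order zero with nonnegative Hermitian principal symbol has real part at least $-C\|\cdot\|_{-1/2}^2$. The constant is uniform in smooth compact families. Hence
$$
\int\langle\mathsf mu,u\rangle\,dt\ge c_1\iint|\chi_1u|^2-C\|\Phi\|_{-1/2}^2 .
$$
The choice of $\chi_1$ and the inequality $\|\Phi\|_{-1/2}^2\le\|\Phi\|_0\|\Phi\|_{-1}$ finish the proof. ∎

### 2.3 An open mapping result

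Fix an even integer $k_0>d/2+3$.

**Theorem 2.6 (Open mapping at high frequencies).** *Let $Z_0$ and $\tau$ be as above. There are a finite-rank spectral projection $\Pi$ of $A$ with $\Pi Z_0$ injective, a neighbourhood $\mathcal U$ of $Z_0$ in $(H^{k_0})^N$, and a continuous map $\mathcal E:\mathcal U\times\mathcal U\to(H^{k_0})^N$ such that, with $Q=1-\Pi$:*

1. *$Q\mathcal E(\Psi,\Psi')=Q\Psi'$;*
2. *$\mathcal E(\Psi,\Psi')=\Psi$ whenever $Q\Psi=Q\Psi'$;*
3. *if $\Psi$ and $\Psi'$ are smooth, then $\mathcal E(\Psi,\Psi')=e^{i\tau A}U_V\Psi$ for some $V\in\mathcal V_\tau$.*

*Proof.* Let $\Pi=1_{[0,\mu]}(A)$. For large $\mu$, the frame $\Pi Z_0$ is injective, and $Q\mathcal GQ+\Pi$ is coercive by Proposition 2.5. Its inverse is regular.

Given $F\in C([0,\tau];H^{k_0})^N$, define $\Phi$, $V$ and $w$ by
$$
\Phi=(Q\mathcal GQ+\Pi)^{-1}Q\Big(\Psi'-\Psi+i\int_0^\tau e^{itA}F\,dt\Big),\qquad V=\mathcal B\Phi,
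$$
$$
Pw=VZ+F,\qquad w(0)=\Psi-Z_0 .
$$
Then $\Phi=Q\Phi$, and Duhamel's formula gives $Qe^{i\tau A}(Z+w)(\tau)=Q\Psi'$. Put $n_k=\|F\|_k+\|\Psi-Z_0\|_k+\|\Psi'-Z_0\|_k$. By (1.2),

$$
\|V\|_k+\|w\|_k\le C_*n_k+C_kn_{k-1},\tag{2.2}
$$

with $C_*$ independent of $k$.

The function $Z+w$ solves (E) as soon as $F=Vw$. Let $\mathcal U$ be the open ball of radius $r$ about $Z_0$. Since $H^{k_0}$ is an algebra, for small $r$ the map $F\mapsto Vw$ is a contraction of $\{\|F\|_{k_0}\le r\}$, uniformly in $\Psi,\Psi'\in\mathcal U$. We also take $r$ so small that $\|V\|_{L^\infty}+\|w\|_{L^\infty}\le1/(2C_*)$ on this set.

At the fixed point, set $\mathcal E=e^{i\tau A}(Z+w)(\tau)$. This map is continuous and satisfies (1). If $Q\Psi=Q\Psi'$, the fixed point is $F=0$ and $V=0$, which gives (2).

It remains to prove (3). For even $k\ge k_0+2$, the operator $\Lambda^k$ is differential. By the Leibniz rule, $\Lambda^k(Vw)-V\Lambda^kw-w\Lambda^kV$ is locally a sum of smooth multiples of $\partial^\alpha V\,\partial^\beta w$, with $|\alpha|,|\beta|\le k-1$ and $|\alpha|+|\beta|\le k$. One of the two orders is at most $k-2$, and $k-3>d/2$. Sobolev multiplication therefore gives
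$$
\|Vw\|_k\le\|V\|_{L^\infty}\|w\|_k+\|w\|_{L^\infty}\|V\|_k+C_k\big(\|V\|_{k-1}\|w\|_{k-2}+\|V\|_{k-2}\|w\|_{k-1}\big).
$$

Let $\Psi,\Psi'$ be smooth, and let $F_m$ be the Picard iterates starting from $F_0=0$. They belong to $C([0,\tau];C^\infty)^N$. If they are bounded for $\|\cdot\|_{k-2}$, then (2.2) and interpolation yield
$$
\|F_{m+1}\|_k\le\tfrac12\|F_m\|_k+C(1+\|F_m\|_{k-1})\le\tfrac34\|F_m\|_k+C'.
$$
By induction they are bounded in every norm. So the limiting $\Phi$ is smooth, and $V\in\mathcal V_\tau$. ∎

## 3 Original, extended and relaxed processes

Let $\mathcal K$ be the space of finite-rank self-adjoint operators on $L^2$ whose range lies in $C_c^\infty(\omega)$. A path of frames is *piecewise smooth* if it is continuous on $[0,T]\times M$ and smooth on each closed piece of a finite subdivision of $[0,T]$.

**Definition 3.1.** A piecewise smooth path $Y$ of frames is:

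- an *original process* if $PY=VY$ with $V\in\mathcal V_T$;
- an *extended process* if $PY=K(t)Y$ with $K(t)\in\mathcal K$;
- a *relaxed process* if $PY=0$ outside $[0,T]\times\kappa$, for some compact $\kappa\subset\omega$.

A relaxed process *joins $\Psi_0$ to $\Psi_1$* if $Y(0)\sim\Psi_0$ and $Y(T)\sim\Psi_1$. It is *strict* if $\max_t\|Y(t)\|_{\rm op}<1$.

Relaxed processes are trajectories of the linear equation with an additive control in $\omega$. The strict ones joining two given frames form a convex set.

**Lemma 3.2.** *If $\Psi\sim\Psi'$ are orthonormal, then $\Psi'=e^{-iK}\Psi$ for some $K\in\mathcal K$.*

*Proof.* Let $\pi$ be the orthogonal projection onto the range of $\Psi'-\Psi$. Since $(1-\pi)\Psi=(1-\pi)\Psi'$, the frames $\pi\Psi$ and $\pi\Psi'$ have the same Gram matrix. Hence a unitary operator of the range of $\pi$ maps one to the other. Write it as $e^{-iK}$ and extend $K$ by zero. ∎

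From now on, $E$ is a fixed orthonormal frame of real functions in $C_c^\infty(\omega)$.

**Lemma 3.3.** *Let $\Psi$ be a relaxed process such that $\Psi(t)$ is orthonormal and $E^*\Psi(t)$ is invertible for all $t$. Then $\Psi$ is an extended process, with*

$$
K=G\Theta^*+\Theta G^*-\Theta(G^*\Psi)\Theta^*,\qquad G=P\Psi,\quad\Theta=E(\Psi^*E)^{-1}.\tag{3.1}
$$

*Proof.* Differentiating $\Psi^*\Psi=I$ shows that $G^*\Psi$ is Hermitian, so $K(t)\in\mathcal K$. Since $\Theta^*\Psi=I$, we get $K\Psi=G$. ∎

## 4 Abundance

By a *family* we mean linear operators $S_c$ on $C^\infty(M)$, indexed by a compact metric space, such that $(c,f)\mapsto S_cf$ is continuous. Families *converge* if $S_cf$ converges in $C^\infty$, uniformly in $c$ and for $f$ in compact sets.

**Definition 4.1.** A family $(S_c)$ is *realizable in time $T$* if it lies in the closure, for this convergence, of the families $(U_{V_c})$ with $V_c\in\mathcal V_T$ and $c\mapsto V_c$ continuous into $C^\infty([0,T]\times M)$. It is *instantaneous* if $(e^{-iTA}S_c)$ is realizable in time $T$ for every $T>0$.

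**Theorem 4.2 (Abundance of potentials).** *Let $K_0\in\mathcal K$ and $K^c(t)\in\mathcal K$. Assume that, on each piece of a fixed subdivision of $[0,T]$, the kernel of $K^c(t)$ depends continuously on $(t,c)$ in $C^\infty(M\times M)$. Let $S_c$ be the propagator of $A+K^c(t)$ from $0$ to $T$. Then $(S_ce^{-iK_0})$ is realizable in time $T$.*

The proof occupies the rest of this section and does not use (O).

### 4.1 A Lie algebra of instantaneous Hamiltonians

Let $\mathfrak g$ be the set of self-adjoint operators $K$, bounded on every $H^k$, $k\in\mathbb N$, such that $(e^{-icK})_{|c|\le r}$ is instantaneous for every $r$. We say that $K_n\to K$ *boundedly* if, on each $H^k$, the $K_n$ are uniformly bounded and converge strongly to $K$.

**Lemma 4.3.**

1. *Realizability in time $T$ is preserved by limits and by continuous changes of parameter. Products of realizable families are realizable, and the times add.*
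2. *If $(S^\tau_c)$ is realizable in time $\tau$ and converges to $(S_c)$ as $\tau\to0$, then $(S_c)$ is instantaneous. Products and limits of instantaneous families are instantaneous.*
3. *$\mathfrak g$ is a real vector space, closed under $i[\cdot,\cdot]$ and under bounded convergence.*

*Proof.* (1) Only products need comment. To approximate $S'_cS_c$ in $H^k$ on a compact set, first approximate $S'_c$ on the compact set of all the corresponding $S_cf$. The chosen propagators are bounded on $H^k$, uniformly in $c$. Then approximate $S_c$ accurately enough.

(2) Let $\tau\to0$ in $e^{-i(T-\tau)A}S^\tau_c$ and in $(e^{-i(T-\tau)A}S'_c)(e^{-i\tau A}S_c)$. The statement on limits follows from (1).

(3) For sums, use the Lie product formula. For commutators, use
$$
\big(e^{-iaK}e^{-ibK'}e^{iaK}e^{ibK'}\big)^n\to e^{-c[K,K']},\qquad a=\sqrt{|c|/n},\quad b=a\operatorname{sgn}c .
$$
Both formulas converge in operator norm on each $H^k$, uniformly for bounded $c$. The numbers $a,b$ depend continuously on $c$. For bounded convergence, use the exponential series. ∎

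### 4.2 Changing the metric

For a smooth time-dependent metric $\gamma$ on $[0,\tau]\times M$, put $A_\gamma=-\operatorname{div}\nabla^\gamma+V_0$. The divergence always refers to the volume of $g$. The Cauchy problem for $A_\gamma+V$ is well posed in $C^\infty$ [15], and we denote its propagator from $0$ to $\tau$ by $U_{\gamma,V}$.

The next estimate is polynomial in $V$. This is what will allow us to justify asymptotic expansions in every Sobolev norm.

**Lemma 4.4.** *Let $\gamma$ be fixed and let $k$ be even. If $V$ is smooth and real and $i\partial_tu=(A_\gamma+V)u+F$, then*
$$
\|u\|_k\le C\big(1+\sup_t\|V(t)\|_{C^k}\big)^k\big(\|u(0)\|_k+\|F\|_k\big).
$$

*Proof.* The $L^2$ estimate does not involve $V$. The norm $\|A_\gamma^{k/2}u(t)\|_0$ is equivalent to $\|u(t)\|_k$. Its derivative is at most
$$
C\big(\|u(t)\|_k+\|V(t)\|_{C^k}\|u(t)\|_{k-1}+\|F\|_k\big).
$$
By interpolation, $\|V\|_{C^k}\|u\|_{k-1}\le\|u\|_k+C\|V\|_{C^k}^k\|u\|_0$. Apply Gronwall's lemma. ∎

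**Lemma 4.5.** *Let $O\subset\omega$ be open. Let $\varphi\in C^\infty(O)$ and $\alpha\in C_c^\infty((0,\tau)\times O)$ be real, with $d\varphi\ne0$, and put $\gamma'=\gamma+\alpha^2d\varphi^2$. There are $V^\lambda\in\mathcal V_\tau$ such that, for every continuous family $V_c\in\mathcal V_\tau$,*
$$
(U_{\gamma,V_c+V^\lambda})\to(U_{\gamma',V_c})\qquad\text{as }\lambda\to\infty .
$$

*Proof.* We use the classical two-scale expansion for a laminate. Gradients and scalar products refer to $\gamma$, and $\langle\cdot\rangle$ denotes the mean over $\vartheta\in\mathbb R/2\pi\mathbb Z$. Set
$$
q=\alpha^2|\nabla\varphi|^2,\qquad\beta=\frac{\alpha|\nabla\varphi|\sqrt{2+q}}{1+q},\qquad p=1+\beta\cos\vartheta .
$$
Then $p>0$, $\langle p\rangle=1$, and $h:=\langle p^{-1}\rangle^{-1}=\sqrt{1-\beta^2}=(1+q)^{-1}$.

Put $b=p(t,x,\lambda\varphi)^{1/2}$ and $V^\lambda=b^{-1}\operatorname{div}\nabla b$. This potential belongs to $\mathcal V_\tau$ and is $O(\lambda^{k+2})$ in $C^k$. For $\psi=b\,u(t,x,\lambda\varphi)$, a direct computation gives
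$$
b\,(i\partial_t-A_\gamma-V_c-V^\lambda)\psi=(\lambda^2L_0+\lambda L_1+L_2)u,
$$
where
$$
\begin{aligned}
L_0u&=|\nabla\varphi|^2\partial_\vartheta(p\,\partial_\vartheta u),\\
L_1u&=\partial_\vartheta(p\,\nabla\varphi\cdot\nabla u)+\operatorname{div}(p\,\partial_\vartheta u\,\nabla\varphi),\\
L_2u&=ip\,\partial_tu+\tfrac i2(\partial_tp)u+\operatorname{div}(p\nabla u)-p(V_0+V_c)u .
\end{aligned}
$$

For $v=v(t,x)$, let $\mathcal Cv$ be the function of mean zero with
$$
\partial_\vartheta\mathcal Cv=\Big(\frac hp-1\Big)\frac{\nabla\varphi\cdot\nabla v}{|\nabla\varphi|^2}.
$$
It is supported over $\operatorname{supp}\alpha$ and satisfies $L_0\mathcal Cv+L_1v=0$. The inverse of $\gamma'$ is $\gamma^{-1}-\alpha^2\nabla\varphi\otimes\nabla\varphi/(1+q)$. Therefore
$$
\langle L_1\mathcal Cv+L_2v\rangle=(i\partial_t-A_{\gamma'}-V_c)v .
$$

We look for a formal solution $u=\sum_n\lambda^{-n}u_n$ with
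$$
u_n=v_n(t,x)+\mathcal Cv_{n-1}+z_n,\qquad v_{-1}=z_0=z_1=0,\qquad\langle z_n\rangle=0 .
$$
The terms of order $\lambda^2$ and $\lambda$ vanish. The term of order $\lambda^{-n}$ vanishes if

$$
L_0z_{n+2}=-L_1(\mathcal Cv_n+z_{n+1})-L_2u_n .\tag{4.1}
$$

The right side has mean zero precisely when
$$
(i\partial_t-A_{\gamma'}-V_c)v_n=-\big\langle L_1z_{n+1}+L_2(\mathcal Cv_{n-1}+z_n)\big\rangle .
$$
Solve these equations recursively, with $v_0(0)=f$ and $v_n(0)=0$ for $n\ge1$. Outside $\operatorname{supp}\alpha$, the right side of (4.1) is independent of $\vartheta$, hence zero. So (4.1) determines a smooth $z_{n+2}$ supported over $\operatorname{supp}\alpha$.

Truncate the series at order $J$. The resulting $\psi$ satisfies $\psi(0)=f$ and $\psi(\tau)=v_0(\tau)+O(\lambda^{-1})$ in every $H^k$. It solves the equation up to $O(\lambda^{1+k-J})$ in $H^k$. For $J$ large in terms of $k$, Lemma 4.4 shows that its distance from the true solution tends to zero in $H^k$. All bounds are uniform in $c$ and for $f$ in compact sets. Since $v_0(\tau)=U_{\gamma',V_c}f$, the lemma follows. ∎

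### 4.3 Nonlocal Hamiltonians on rings

A *ring* is an open subset of $\omega$ with coordinates $(\theta,y)\in(\mathbb R/L\mathbb Z)\times B$, where $B\subset\mathbb R^{d-1}$ is an open box. Write the volume as $\rho\,d\theta\,dy$, and set $D=-i\rho^{-1/2}\partial_\theta\rho^{1/2}$ and $\delta=\pi/L$. The symmetric operator $D-\delta$ is invertible on compactly supported smooth functions on the ring. Its inverse is

$$
\mathsf Ru(\theta,y)=\frac i2\rho^{-1/2}\int_{\theta-L}^\theta e^{i\delta(\theta-\theta')}(\rho^{1/2}u)(\theta',y)\,d\theta'.\tag{4.2}
$$

The next proof adapts the adiabatic elimination of a detuned level, familiar in quantum optics. The level here is a fast wave circulating around the ring.

**Proposition 4.6.** *If $a$ is smooth and compactly supported in a ring, then $K=\bar a\mathsf Ra$ belongs to $\mathfrak g$.*

*Proof.* By (4.2), $K$ is self-adjoint and bounded on every $H^k$. Let $\Sigma$ be the union of the circles $\{y=\text{const}\}$ that meet $\operatorname{supp}a$.

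*Step 1: flattening the ring.* Choose a real cutoff $\zeta$, compactly supported in the ring and equal to $1$ near $\Sigma$. Dilating the coordinates only multiplies $K$ by a positive constant. So we may assume that $g_0=d\theta^2+dy^2>g$ on $\operatorname{supp}\zeta$.

By Nash's decomposition [20], a positive definite symmetric tensor is locally a finite sum $\sum\mu_l^2d\varphi_l^2$, with smooth $\mu_l$ and with $\varphi_l$ linear in a chart. Using a partition of unity by squares, we write $\zeta^2(g_0-g)$ as a finite sum of such terms with compact supports.

Take a real $\sigma\in C_c^\infty(0,1)$ equal to $1$ on $[1/4,3/4]$, and put
$$
\gamma(t)=g+\sigma(t/\tau)^2\zeta^2(g_0-g).
$$
By repeated use of Lemma 4.5, the family $(U_{\gamma,V_c})$ is realizable in time $\tau$ for every continuous family $V_c\in\mathcal V_\tau$.

*Step 2: the fast wave.* Fix a real $\eta_1\in C_c^\infty(1/4,3/4)$ with $\int\eta_1^2=2$. For $0\le c\le r$, put $\eta(t)=\sqrt{c/\tau}\,\eta_1(t/\tau)$. Fix a sign $\varsigma=\pm1$, and let $\varepsilon\to0$ with $\lambda=\varsigma\varepsilon^{-2}\in(2\pi/L)\mathbb Z$. Consider
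$$
V_c=\varepsilon^{-1}\eta\,(ae^{i\phi}+\bar ae^{-i\phi})\in\mathcal V_\tau,\qquad\phi=\lambda\theta-(\lambda^2+2\lambda\delta)t .
$$
Write $P_\gamma=i\partial_t-A_\gamma$. Near $\operatorname{supp}\eta\times\Sigma$ we have $\gamma=g_0$, so there
$$
e^{-in\phi}P_\gamma e^{in\phi}=P_\gamma+(n-n^2)\lambda^2-2n\lambda(D-\delta).
$$

We look for $\psi=\sum_{n\in\mathbb Z}u_ne^{in\phi}$, with $u_n$ supported in $\operatorname{supp}\eta\times\Sigma$ for $n\ne0$. The equation $P_\gamma\psi=V_c\psi$ follows from

$$
(n-n^2)u_n=\varepsilon^3\eta(au_{n-1}+\bar au_{n+1})+2n\varsigma\varepsilon^2(D-\delta)u_n-\varepsilon^4P_\gamma u_n\quad(n\ne0,1),\tag{4.3}
$$

$$
u_1=-\tfrac\varsigma2\mathsf R\big[\varepsilon\eta(au_0+\bar au_2)-\varepsilon^2P_\gamma u_1\big],\tag{4.4}
$$

and $P_\gamma u_0=\varepsilon^{-1}\eta(au_{-1}+\bar au_1)$. By (4.4), the last equation can be written as

$$
\big(P_\gamma+\tfrac\varsigma2\eta^2K\big)u_0=\varepsilon^{-1}\eta\,au_{-1}-\tfrac\varsigma2\eta\,\bar a\mathsf R\big[\eta\bar au_2-\varepsilon P_\gamma u_1\big].\tag{4.5}
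$$

Expand $u_n=\sum_{j\ge0}\varepsilon^ju_{n,j}$. For $n\ne0$, equations (4.3) and (4.4) express $u_{n,j}$ through coefficients of order less than $j$, and they preserve the support condition. For $n\ne0,1$, only orders at most $j-2$ occur. Hence the coefficient of $\varepsilon^j$ on the right of (4.5) involves only orders less than $j$. So (4.5) determines $u_{0,j}$, with $u_{0,0}(0)=f$ and $u_{0,j}(0)=0$ for $j\ge1$. At each order, only finitely many $n$ occur.

Truncation at order $J$ leaves an error $O(\varepsilon^{J-3-2k})$ in $H^k$ in the equation. The potential is $O(\varepsilon^{-1-2k})$ in $C^k(M)$. At $t=0$ and $t=\tau$, only $u_0$ is present. Lemma 4.4, with $J$ large, therefore shows that $(U_{\gamma,V_c})$ converges to the family $(S_c^\tau)$ of propagators of $A_\gamma-\frac\varsigma2\eta^2K$. By Step 1, $(S_c^\tau)$ is realizable in time $\tau$.

*Step 3: short times.* In the variable $s=t/\tau$, the equation for $S_c^\tau$ reads
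$$
i\partial_su=\big(\tau A_\gamma-\tfrac{\varsigma c}2\eta_1(s)^2K\big)u,
$$
and $\gamma$, as a function of $s$, does not depend on $\tau$. Differentiating $\|A_\gamma^{k/2}u\|_0$ gives bounds in every $H^k$, uniformly for $\tau\le1$. So $\tau A_\gamma u=O(\tau)$ in every norm, and $S_c^\tau\to e^{i\varsigma cK}$.

By Lemma 4.3, both families $(e^{\pm icK})_{0\le c\le r}$ are instantaneous, for every $r$. Finally, $e^{-icK}=e^{-i(c+r)K}e^{irK}$. ∎

### 4.4 From rings to finite-rank operators

**Proposition 4.7.** $\mathcal K\subset\mathfrak g$.

*Proof.* The complex Lie algebra $\mathfrak h=\mathfrak g+i\mathfrak g$ is stable under adjoints, and $\mathfrak g$ is its self-adjoint part. It contains the limit of any sequence of its elements that converges boundedly together with the adjoints. By Proposition 4.6 and polarization, it contains $\bar b\,\mathsf Ra$ for all $a,b$ compactly supported in a common ring.

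Around a given point of $\omega$, choose coordinates in which the volume is a constant multiple of $dx$. After a dilation, the chart contains as large a ball as we wish. For each $j$ there is then a ring containing the cube $(-4,4)^d$, on which $\theta=x_j$ and $y$ consists of the other coordinates. To obtain it, take a tube around a large closed plane curve that contains a straight segment. This uses $d\ge2$.

Put $I=(-1,1)$, $J=(2,3)$ and $B_j=J^j\times I^{d-j}$. The boxes $B_0,\dots,B_d$ are disjoint. Let $f_j\in C_c^\infty(I)$, $h_j\in C_c^\infty(J)$ and $\chi_j\in C_c^\infty(J^{j-1}\times I^{d-j})$. In (4.2), the factor $e^{i\delta(\theta-\theta')}$ can be absorbed into $a$ and $b$. Hence $\mathfrak h$ contains
$$
T_ju=\chi_j(y)^2\,h_j(x_j)\int\overline{f_j(x_j')}\,u(x_j',y)\,dx_j' .
$$
This operator depends only on $u|_{B_{j-1}}$, and its values are supported in $B_j$. So $T_1T_j=0$ for $j\ge2$, and
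$$
[T_d,[\dots,[T_2,T_1]]]=T_d\cdots T_1 .
$$
Choose $\chi_j=1$ on the support of $h_1\otimes\dots\otimes h_{j-1}\otimes f_{j+1}\otimes\dots\otimes f_d$. The product is then a nonzero constant times $(\otimes h_j)(\otimes f_j)^*$. By density of tensor products, $hf^*\in\mathfrak h$ for all $f\in C_c^\infty(B_0)$ and $h\in C_c^\infty(B_d)$.

For $\|h\|_0=1$ we have

$$
[fh^*,h\tilde f^*]=f\tilde f^*-\langle f,\tilde f\rangle\,hh^* .\tag{4.6}
$$

Take $f,\tilde f\in C_c^\infty(B_0)$, and replace $h\in C_c^\infty(B_d)$ by $h^{(n)}=e^{inx_1}h$. Since $\|h^{(n)}\|_k\|h^{(n)}\|_{-k}$ is bounded, the operators $h^{(n)}h^{(n)*}$ are uniformly bounded on each $H^k$. They tend to zero on smooth functions, so they tend to zero boundedly. Thus $f\tilde f^*\in\mathfrak h$.

We have covered $\omega$ by boxes of the type $B_0$. Call two such boxes *linked* if $f\tilde f^*\in\mathfrak h$ for all test functions $f$ in the first and $\tilde f$ in the second. Each box is linked to itself. If $B$ is linked to $B'$, and $B'$ meets $B''$, then (4.6) with $h$ supported in $B'\cap B''$ shows that $B$ is linked to $B''$. Since $\omega$ is connected, all boxes are linked. A partition of unity completes the proof. ∎

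*Proof of Theorem 4.2.* Use step functions in $t$ and a partition of unity in $c$. They approximate $K^c(t)$, uniformly and in operator norm on any given $H^k$, by operators $\sum_l\mu_l(c)K_l(t)$. Here the sum is finite, $\mu_l$ is continuous, and $K_l(t)\in\mathcal K$ is piecewise constant. By Duhamel's formula, the propagators are close as well.

On an interval of constancy of length $s$,
$$
e^{-is(A+\sum\mu_lK_l)}=\lim_{n\to\infty}\Big(e^{-isA/n}\prod_le^{-is\mu_lK_l/n}\Big)^n .
$$
The convergence holds in operator norm on each $H^k$, uniformly in $c$, because the $K_l$ are smoothing. By Proposition 4.7 and Lemma 4.3, each of the $n$ factors is realizable in time $s/n$. This remains true when the first factor is multiplied on the right by $e^{-iK_0}$. Lemma 4.3(1) concludes the proof. ∎

## 5 The main result

**Theorem 5.1 (A convex criterion for exact reachability).** *Assume (O). Let $T>0$, and let $\Psi_0,\Psi_1$ be smooth orthonormal $N$-frames.*

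1. *If a strict relaxed process joins $\Psi_0$ to $\Psi_1$ in time $T$, then $U_V\Psi_0=\Psi_1$ for some $V\in\mathcal V_T$.*
2. *The converse holds if $\Psi_0$ and $\Psi_1$ are independent on $\omega$.*

**Corollary 5.2 (Simultaneous global exact controllability).** *Assume (O). There is $T_*<\infty$, depending only on $A$ and $\omega$, with the following property. For every $T>T_*$, every $N$, and all smooth orthonormal $N$-frames $\Psi_0,\Psi_1$, there is $V\in\mathcal V_T$ such that $U_V\Psi_0=\Psi_1$.*

**Remark 5.3.** By linearity, the corollary extends to any two smooth frames with the same Gram matrix, and this condition is necessary. In particular, any two finite-rank density matrices with smooth ranges and the same eigenvalues, counted with multiplicity, are exactly connected. So are any two normalized Slater determinants of $N$ smooth orbitals, for noninteracting particles.

## 6 Proofs of the main results

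### 6.1 Proof of the convex criterion (Theorem 5.1)

We begin with (1). Let $Y$ be the strict relaxed process.

*Step 1: storing the missing mass in $\omega$.* Set
$$
\Psi(t)=(1-EE^*)Y(t)+E\big(I-Y(t)^*(1-EE^*)Y(t)\big)^{1/2}.
$$
By strictness, the matrix under the square root is positive definite. So $\Psi$ is a relaxed process joining $\Psi_0$ to $\Psi_1$. Each $\Psi(t)$ is orthonormal, and $E^*\Psi(t)$ is invertible.

By compactness, there is $\delta_0>0$ such that
$$
\mathcal R(X)=(1-EE^*)X+E\,\operatorname{pol}(E^*X)\big(I-X^*(1-EE^*)X\big)^{1/2}
$$
is defined and smooth in $X$ whenever $\|X-\Psi(t)\|_0<\delta_0$ for some $t$. The frame $\mathcal R(X)$ is orthonormal, $E^*\mathcal R(X)$ is invertible, and $\mathcal R(X)-X$ is supported in $\operatorname{supp}E$. If $X$ is orthonormal, then $\mathcal R(X)=X$. Put $\delta_1=\delta_0/\|W_{T/4}\|$.

*Step 2: the intermediate frames.* By Lemma 2.4, choose a nondegenerate orthonormal $Z_0$ with $\|Z_0-\Psi(T/2)\|_0<\delta_1$. Choose $\tau<T/4$ so small that Theorem 2.6 applies and
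$$
\|e^{-i\tau A}Z_0-\Psi(T/2+\tau)\|_0<\delta_1 .
$$
Let $\Pi,Q,\mathcal U,\mathcal E$ be given by that theorem.

The orthonormal $N$-frames $o$ in the range of $\Pi$ form a finite-dimensional manifold, which contains $o_0=\operatorname{pol}(\Pi Z_0)$. The frames
$$
Z^o=QZ_0+o\,(Z_0^*\Pi Z_0)^{1/2}
$$
are smooth and orthonormal, and $Z^{o_0}=Z_0$. In a chart of this manifold, fix a closed ball $\mathbb B$ centred at $o_0$. Take it so small that $Z^o\in\mathcal U$ and $\|Z^o-\Psi(T/2)\|_0<\delta_1$ for all $o\in\mathbb B$.

*Step 3: approximate steering.* The time reversal of $W_{T/4}$, extended by zero, gives relaxed processes $w^o$ on $[0,T/2]$ with
$$
w^o(0)=0,\qquad w^o(T/2)=Z^o-\Psi(T/2),\qquad\|w^o\|_0<\delta_0 .
$$
They depend continuously on $o$ in $C^\infty$. By Lemma 3.3, $\mathcal R(\Psi+w^o)$ is an extended process from $\Psi(0)$ to $Z^o$. By (3.1), its Hamiltonian satisfies the continuity assumption of Theorem 4.2. By Lemma 3.2, $\Psi(0)=e^{-iK_0}\Psi_0$ with $K_0\in\mathcal K$.

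Hence, for each $\varepsilon>0$, Theorem 4.2 provides a continuous map $o\mapsto V^-_o\in\mathcal V_{T/2}$ such that
$$
\Psi^o_\varepsilon:=U_{V_o^-}\Psi_0\quad\text{satisfies}\quad\|\Psi^o_\varepsilon-Z^o\|_{k_0}<\varepsilon\qquad\forall o\in\mathbb B .
$$

In the same way, $W_{T/4}$ and $\mathcal R$ give an extended process on $[T/2+\tau,T]$ from $e^{-i\tau A}Z_0$ to $\Psi(T)\sim\Psi_1$. Apply the preceding argument to its time reversal. We obtain $V^+\in\mathcal V_{T/2-\tau}$ such that
$$
\Psi'_\varepsilon:=e^{i\tau A}U_{V^+}^{-1}\Psi_1\quad\text{satisfies}\quad\|\Psi'_\varepsilon-Z_0\|_{k_0}<\varepsilon .
$$
All these frames are smooth and orthonormal.

*Step 4: the fixed point.* For small $\varepsilon$, define
$$
F_\varepsilon(o)=\operatorname{pol}\big(\Pi\,\mathcal E(\Psi^o_\varepsilon,\Psi'_\varepsilon)\big),\qquad o_\varepsilon=\operatorname{pol}(\Pi\Psi'_\varepsilon).
$$
The map $F_\varepsilon$ is continuous. By Theorem 2.6(2), $\mathcal E(Z^o,Z_0)=Z^o$, and $\operatorname{pol}(\Pi Z^o)=o$. So, as $\varepsilon\to0$, $F_\varepsilon$ tends to the identity uniformly on $\mathbb B$, while $o_\varepsilon\to o_0$.

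For small $\varepsilon$, the map $o\mapsto o-F_\varepsilon(o)+o_\varepsilon$, read in the chart, sends $\mathbb B$ into itself. Brouwer's theorem gives $o\in\mathbb B$ with $F_\varepsilon(o)=o_\varepsilon$.

For this $o$, let $X=\mathcal E(\Psi^o_\varepsilon,\Psi'_\varepsilon)$. By Theorem 2.6, $X=e^{i\tau A}U_{V^0}\Psi_\varepsilon^o$ for some $V^0\in\mathcal V_\tau$, and $QX=Q\Psi'_\varepsilon$. Both $X$ and $\Psi'_\varepsilon$ are orthonormal, so $\Pi X$ and $\Pi\Psi'_\varepsilon$ have the same Gram matrix. They also have the same polar factor. Hence $X=\Psi'_\varepsilon$, that is,
$$
U_{V^+}U_{V^0}U_{V_o^-}\Psi_0=\Psi_1 .
$$
The concatenation of these three controls belongs to $\mathcal V_T$. This proves (1).

For (2), let $\Psi(t)$ be an original process from $\Psi_0$ to $\Psi_1$. By (1.1) and continuity, there are $\chi\in C_c^\infty(\omega;[0,1])$ and $t_0<T/2$ such that $\|(1-\chi)\Psi(t)\|_{\rm op}<1$ on $[0,t_0]\cup[T-t_0,T]$. Lemma 2.1 and its time reversal give a relaxed process $w$ from $\Psi_0$ to $\Psi_1$ that vanishes on $[t_0,T-t_0]$. For small $\varepsilon>0$, the relaxed process
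$$
(1-\chi)\big((1-\varepsilon)\Psi+\varepsilon w\big)
$$
is strict, and it joins $\Psi_0$ to $\Psi_1$. ∎

### 6.2 Proof of global controllability (Corollary 5.2)

Call $T_1$ a *clearing time* if, for every $N$ and every frame $X$ with $\|X\|_{\rm op}<1$, there is a strict relaxed process with $Y(0)=X$ and $Y(T_1)=0$.

**Lemma 6.1.** *If $T_1$ is a clearing time, then Corollary 5.2 holds with $T_*=2T_1$.*

*Proof.* Let $T>2T_1$. By Lemma 2.2, we can use arbitrarily short intervals of free evolution at both ends to reduce to frames that are independent on $\omega$. Choose $\chi$ satisfying (1.1) for both frames. Steer $(1-\chi)\Psi_0$ to zero in time $T_1$, and remain at zero. During the last interval of length $T_1$, reach $(1-\chi)\Psi_1$ by time reversal. This is a strict relaxed process joining $\Psi_0$ to $\Psi_1$, so Theorem 5.1 applies. ∎

It remains to find a clearing time. Let $\chi\in C_c^\infty(\omega;[0,1])$ equal $1$ on the set $\kappa$ given by (O) for $T=1$. The contraction semigroup $S(t)=e^{-t(iA+\chi^2)}$ preserves smoothness. By (O), Duhamel's formula and the energy identity,
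$$
\|f\|_0^2\le C\int_0^1\|\chi e^{-itA}f\|_0^2\,dt\le4C\int_0^1\|\chi S(t)f\|_0^2\,dt=2C\big(\|f\|_0^2-\|S(1)f\|_0^2\big).
$$
So $\|S(1)\|<1$. Choose $t_1$ with $\|W_1\|\,\|S(t_1)\|\le1$.

Follow $S(t)X$ on $[0,t_1]$, and then $W_1S(t_1)X$ for one more unit of time. This relaxed process ends at zero. At each time it is the image of $X$ under a complex-linear contraction of $L^2$, so its operator norm never exceeds $\|X\|_{\rm op}$. Hence $t_1+1$ is a clearing time, for all $N$ at once. ∎

## 7 An application to small times

**Theorem 7.1.** *Assume (O). The following conditions are equivalent.*

1. *Corollary 5.2 holds with $T_*=0$.*
2. *Corollary 5.2 holds with $T_*=0$ for $N=1$.*
3. *No nonzero function in $H^2(M)$ vanishes almost everywhere on $\omega$.*

Condition (3) holds whenever $M\setminus\omega$ has measure zero. For $d\le3$ it means exactly that $\omega$ is dense, because $H^2\subset C^0$. In particular, for $\omega=M$, simultaneous global exact controllability holds in every time on every closed connected manifold of dimension at least two.

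*Proof.* Clearly (1) implies (2).

To see that (2) implies (3), we use a speed limit, as in [18]. Suppose that $0\ne\zeta\in H^2$ vanishes on $\omega$. Every solution of norm one satisfies $|\frac d{dt}\langle\psi,\zeta\rangle|\le\|A\zeta\|_0$, whatever the control. Choose a smooth unit vector $f$ with $\langle f,\zeta\rangle\ne0$. Steering $f$ to $-f$ requires $T\|A\zeta\|_0\ge2|\langle f,\zeta\rangle|$, so (2) fails.

Now assume (3). By duality, $C_c^\infty(\omega)$ is dense in $H^{-2}$. By Lemma 6.1, it suffices to show that $2T$ is a clearing time for every $T>0$.

Let $\|X\|_{\rm op}<1$. Take a smooth $\rho:[0,T]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $T$. The path $Y_*=\rho(t)e^{-itA}X$ satisfies $PY_*=F$, where $F=i\rho'e^{-itA}X$ has compact support in $(0,T)\times M$. By density, $F$ can be approximated in $C^1([0,T];H^{-2})^N$ by functions $G\in C_c^\infty((0,T)\times\omega)^N$.

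Let $PY=G$ with $Y(0)=X$. An integration by parts in Duhamel's formula, using $e^{isA}=-iA^{-1}\partial_se^{isA}$, gives
$$
\|Y-Y_*\|_0\le C\,\|G-F\|_{C^1([0,T];H^{-2})}.
$$
So we can make $Y$ strict and $Y(T)$ as small as we wish. Continuing with $W_TY(T)$ gives a strict relaxed process from $X$ to zero in time $2T$. ∎

## Appendix. An example on why observability is needed

Here we do not assume (O). Suppose that, for $N=1$ and some $T$, any two smooth unit vectors are joined by a control in $\mathcal V_T$. We claim that, for every open set $\omega'\supset\overline\omega$,

$$
\|f\|_0\le C\int_0^T\|e^{-itA}f\|_{H^1(\omega')}\,dt\qquad\forall f\in C^\infty(M).\tag{A.1}
$$

Let $\|f\|_0=1$ and $u=e^{-itA}f$. Take a real $\chi\in C_c^\infty(\omega')$ equal to $1$ on $\omega$, and put $J=\int_0^T\|[A,\chi]u(t)\|_0\,dt$. Let $\psi$ be a controlled solution from $f$ to $-u(T)$.

Since $V(1-\chi)=0$, the quantity $\langle\psi,(1-\chi)u\rangle$ varies by at most $J$ on $[0,T]$. Hence
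$$
2\le J+\|\chi u(0)\|_0+\|\chi u(T)\|_0 .
$$
The function $\|\chi u(t)\|_0$ also varies by at most $J$, so it is bounded by its mean plus $J$. This proves (A.1).

On the round sphere $S^2$ with constant $V_0$, the normalized eigenfunctions proportional to $(x_1+ix_2)^n$ tend to zero in $H^1$ outside every neighbourhood of the equator. If $\overline\omega$ misses the equator, they violate (A.1). In that case the conclusion of Corollary 5.2 fails for every $T$, already for $N=1$.
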